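\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bE}{\mathbf E}
\newcommand{\unf}{\mathcal T_\eps}
\newcommand{\pot}{L^2_{\mathsf{pot}}}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\dex}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Stochastic unfolding and equilibrium fluctuations of lattice gases without a spectral gap}
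\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The density fluctuations of a reversible lattice gas in equilibrium are expected to converge, under diffusive scaling, to an Ornstein--Uhlenbeck process whose diffusion matrix is given by the Green--Kubo formula. For non-gradient dynamics the known proofs need a spectral gap of order $n^{-2}$ in boxes of side $n$. We prove the convergence without any spectral gap. The result covers Kawasaki dynamics of the ferromagnetic Ising model at every non-critical point of the phase diagram, including the pure phases at low temperature. It also covers the Kob--Andersen models at every density. The proof adapts the stochastic unfolding method from homogenization theory. Its main ingredient is a compactness theorem for unfolded gradients, which replaces Varadhan's decomposition of closed forms and is obtained by conditioning on macroscopic cubes with a randomly thinned boundary layer.

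\medskip\noindent
{\bf Keywords:} equilibrium fluctuations, non-gradient systems, stochastic unfolding, Kawasaki dynamics, kinetically constrained models
\end{abstract}

\tableofcontents

\section{Introduction}

A stochastic lattice gas describes particles that hop on $\Z^d$, subject to exclusion and to a local interaction. If the dynamics is reversible, small deviations of the density from equilibrium should relax according to a heat equation. The diffusion matrix $D$ should be the one predicted by the Green--Kubo formula, and the noise should be Gaussian. This conjecture is formulated in Spohn's monograph \cite[Part II, Chapters 2 and 7]{Spohn}.

The first proofs, by Brox and Rost \cite{BR} and by De Masi, Presutti, Spohn and Wick \cite{DPSW}, concern \emph{gradient} systems, in which the particle current happens to be a discrete gradient. Generic models lack this property. They became accessible through the method of Varadhan \cite{Var} and Quastel \cite{Qua}, see also \cite[Chapter 7]{KL}. It was applied to equilibrium fluctuations by Lu \cite{Lu}, Funaki \cite{Fun} and Chang \cite{Cha}. Varadhan and Yau \cite{VY} extended it to the hydrodynamic limit of lattice gases whose Gibbs measures are strongly mixing. The core of the method is a decomposition of closed forms. Its proof, including the general version in \cite{BS}, uses that the dynamics in a box of side $n$ with a fixed number of particles has a spectral gap of order $n^{-2}$, as in \cite{LY}. The recent approach through quantitative homogenization \cite{GMN,FGW,GYZ} works with non-degenerate rates and a product or Poisson reference measure, where such a gap is available.
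\medskip

Two much studied models fall outside this theory. The first is Kawasaki dynamics of the Ising model below the critical temperature. Here strong mixing fails, and the gap can be exponentially small \cite{CCM}. The second is the Kob--Andersen model of glassy dynamics \cite{KA}. It has blocked configurations, so that its finite-volume dynamics is not even irreducible. For this model the infinite-volume dynamics is ergodic \cite{TBF}, and relaxation is diffusive in the presence of boundary reservoirs \cite{MST}. Shapira \cite{Sha} obtained a hydrodynamic limit after softening the constraint. For a constrained model of gradient type see \cite{GLT}. To our knowledge, the fluctuation conjecture has remained open for both models.
\medskip

Our approach comes from homogenization. Heida, Neukamm and Varga \cite{HNV} (see \cite{NV} for a discrete version) apply to a random field $u$ the isometry
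\[
(\unf u)(\omega,x)=u(\tau_{-x/\eps}\omega,x).
\]
It turns the two-scale convergence in the mean of \cite{BMW} into weak convergence in a fixed space. The weak limit of an unfolded gradient is the sum of a macroscopic gradient and a potential field. Convex problems are then homogenized by lower semicontinuity and a recovery sequence.

We apply this scheme to the resolvent equation of the particle system, with the configuration in the role of the random medium. The difficulty lies in showing that the remainder of an unfolded gradient is a potential field. As in Varadhan's argument, we take conditional expectations on a cube and average over translations. This produces a boundary term, which Varadhan controls by the spectral gap. We use two other observations:
\begin{itemize}
\item The solution of the resolvent equation is bounded in $L^2$. On cubes of \emph{macroscopic} size, this bound has the same order as the one that a spectral gap would give.
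\item If the boundary layer of the cube is thinned at random, the boundary term is dominated by martingale increments. These add up to at most the squared $L^2$-norm.
\end{itemize}

The main result is Theorem~\ref{T:main}. It assumes a weak form of decay of correlations for the single Gibbs measure under consideration, and that two neighbouring occupations can typically be exchanged by allowed moves. The rates may vanish. Corollaries~\ref{C:ising} and~\ref{C:KA} settle the conjecture for the two models above. We do not treat the nonlinear hydrodynamic limit, nor the critical point of the Ising model.
\medskip

\textbf{Structure of the paper.} Section~\ref{S:2} describes the setting, introduces the unfolding operator and establishes the compactness theorem. Section~\ref{S:3} contains the fluctuation theorem and the two applications. In both sections the proofs are collected at the end. A combinatorial lemma on the Kob--Andersen model is proved in the appendix.

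\section{Stochastic unfolding for lattice gases}\label{S:2}

\subsection{Description of the lattice gas}

Let $d\ge1$, $\Omega=\{0,1\}^{\Z^d}$ and $\Lambda_n=[-n,n]^d\cap\Z^d$. Shifts act on functions by $(\tau_x\varphi)(\eta)=\varphi(\eta_{x+\cdot})$. A function is \emph{local} if it depends on finitely many sites. We identify the bond $b=\{x,x+e_i\}$ with the pair $(x,i)$. The configuration $\eta^b$ is obtained from $\eta$ by exchanging the occupations at the two endpoints, and $\nabla_bF(\eta)=F(\eta^b)-F(\eta)$.

\begin{assumption}\label{A:set}
The measure $\mu$ is a shift-invariant Gibbs measure for a shift-invariant, real-valued interaction of finite range, with formal Hamiltonian $H$. The rates $c_{x,i}=\tau_xc_{0,i}\ge0$ are local and satisfy detailed balance, $c_b(\eta)=c_b(\eta^b)e^{-\nabla_bH(\eta)}$.
\end{assumption}

Fix $R\ge1$ such that $c_{0,i}$ and the single-site conditional probabilities of $\mu$ at $0$ and $e_i$ depend only on the sites in $\Lambda_R$. We write $\ex{\cdot}$ for the expectation under $\mu$, $\|\cdot\|$ for the norm of $L^2(\mu)$, and $\rho=\ex{\eta_0}\in(0,1)$. For $A\subset\Z^d$ let $\cF_A=\sigma(\eta_x:x\in A)$, and let $E_A$ be the conditional expectation given $\cF_A$.

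The operator $L=\sum_bc_b\nabla_b$ generates a Markov process $\eta(t)$ that is reversible with respect to $\mu$. The local functions form a core for $L$ in $L^2(\mu)$, see \cite[Chapters I and IV]{Lig}. The Dirichlet form is
\[
\cE(F)=\sum_b\|\Gamma_bF\|^2,\qquad \Gamma_b:=\sqrt{c_b/2}\;\nabla_b .
\]
The operators $\nabla_b$ and $\Gamma_b$ are bounded on $L^2(\mu)$, and their adjoints preserve local functions. The density of the image of $\mu$ under $\eta\mapsto\eta^b$ is $e^{-\nabla_bH}$. Hence, for $b=(x,i)$,
\begin{equation}\label{comm}
\Gamma_bE_A=E_A\Gamma_b\quad\text{if }x+\Lambda_R\subset A,\qquad\quad \Gamma_bE_A=0\quad\text{if }b\cap A=\emptyset .
\end{equation}
Throughout Section~\ref{S:2} we make the following assumptions.
\begin{itemize}
\item[(A1)] (Screening). For every local $\varphi$ we have $\sup_{A\subset\Z^d}\|E_A\varphi-E_{A\cap\Lambda_K}\varphi\|\to0$ as $K\to\infty$.
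\item[(A2)] (Summable covariances). For all local $\varphi,\varphi'$ there is $\gamma\in\ell^1(\Z^d)$ such that
\[
|\Cov(E_A\varphi,E_B\tau_x\varphi')|\le\gamma(x)\qquad\text{for all }x\in\Z^d\text{ and }A,B\subset\Z^d .
\]
\item[(A3)] (Connectivity). For $b=(0,i)$ let $G_n$ be the event that $\eta^b$ can be reached from $\eta$ by exchanges of positive rate along bonds in $\Lambda_n$. Then $n^d\mu(G_n^c)\to0$ for every $i$.
\end{itemize}
Conditions (A1) and (A2) are trivial for product measures, and (A3) is trivial for strictly positive rates.

\subsection{Fluctuation fields and the unfolding operator}

For local $\varphi,\varphi'$ set
\[
\dex{\varphi,\varphi'}=\sum_{x}\Cov(\varphi,\tau_x\varphi'),\qquad \chi=\dex{\eta_0,\eta_0}.
\]
Let $\cH$ be the Hilbert space obtained from this semi-inner product by quotient and completion. In $\cH$ constants vanish and $\tau_x\varphi=\varphi$.

Let $H^\infty$ be the space of functions on $\R^d$ with all derivatives in $L^2$, and let $\cS$ be the Schwartz space. For $v\in H^\infty$ and $0<\eps\le1$ we define
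\[
Y_\eps(\varphi,v)=\eps^{d/2}\sum_xv(\eps x)\big(\tau_x\varphi-\ex\varphi\big),\qquad Y_\eps(v)=Y_\eps(\eta_0,v).
\]
By (A2), Young's inequality and dominated convergence,
\begin{equation}\label{young}
\Big\|\sum_xa(x)\big(\tau_x\varphi-\ex\varphi\big)\Big\|^2\le C_\varphi\sum_xa(x)^2,\qquad
\ex{Y_\eps(\varphi,v)Y_\eps(\varphi',v')}\to\dex{\varphi,\varphi'}\int vv' .
\end{equation}
We call a sequence $(F_\eps)$ in the domain of $\cE$ \emph{admissible} if
\[
\sup_\eps\big(\|F_\eps\|^2+\eps^{-2}\cE(F_\eps)\big)<\infty .
\]
Admissible sequences see a local observable only through its component along the density.

\begin{prop}[Projection on the density]\label{P:BG}
We have $\chi>0$. If $(F_\eps)$ is admissible, $\varphi$ is local and $v\in C_c^\infty(\R^d)$, then
\[
\ex{F_\eps Y_\eps(\varphi,v)}-\chi^{-1}\dex{\varphi,\eta_0}\,\ex{F_\eps Y_\eps(v)}\to0 .
\]
\end{prop}
\textit{(The proof is in Section~\ref{S:2p}.)}
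\medskip

This is a form of the Boltzmann--Gibbs principle of \cite{BR,DPSW}. Its proof also gives the static central limit theorem.

\begin{lemma}[Static fluctuations]\label{L:static}
For $v\in\cS$, the variable $Y_\eps(v)$ converges in law to a centred Gaussian with variance $\chi\int v^2$.
\end{lemma}
\textit{(The proof is in Section~\ref{S:2p}.)}

\begin{defn}[Unfolding operator]
For a family $G=(G_{x,i})$ in $L^2(\mu)$ with $\sum_{x,i}\|G_{x,i}\|^2<\infty$, we define $\unf G\in L^2(\R^d;L^2(\mu)^d)$ by
\[
(\unf G)_i(y)=\eps^{-d/2}\,\tau_{-x}G_{x,i},\qquad x=\lfloor y/\eps\rfloor .
\]
\end{defn}
Since $\mu$ is shift invariant, $\unf$ is a linear isometry. In particular, the \emph{unfolded gradient} $\eps^{-1}\unf\Gamma F$ has squared norm $\eps^{-2}\cE(F)$.

\subsection{Two-scale limits of gradients}

For $\xi\in\R^d$ and a local function $w$ define $J\xi,\bar\Gamma w\in L^2(\mu)^d$ by
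\[
(J\xi)_i=\sqrt{c_{0,i}/2}\;\xi_i(\eta_0-\eta_{e_i}),\qquad
(\bar\Gamma w)_i=\sum_x\Gamma_{0,i}\tau_{-x}w=\sum_x\tau_{-x}\Gamma_{x,i}w .
\]
The sums are finite. Let $\pot$ be the closure of the range of $\bar\Gamma$ in $L^2(\mu)^d$. The diffusion matrix is the symmetric matrix $D\ge0$ given by
\begin{equation}\label{D}
\chi\,\xi\cdot D\xi=\inf_{w\text{ local}}\|J\xi+\bar\Gamma w\|^2=\operatorname{dist}(J\xi,\pot)^2 .
\end{equation}
This is the variational form of the Green--Kubo formula \cite[Part II, Section 2.2]{Spohn}. For $u\in L^2(\R^d)$ we set
\[
\cE_{\hom}(u)=\chi\,(2\pi)^{-d}\int k\cdot Dk\,|\hat u(k)|^2\,dk\in[0,\infty].
\]
For $u\in H^1(\R^d)$ this equals $\chi\int\nabla u\cdot D\nabla u$.

\begin{prop}[Compactness]\label{P:comp}
Let $(F_\eps)$ be admissible. There are $u\in L^2(\R^d)$ and $\omega\in L^2(\R^d;L^2(\mu)^d)$ such that, along a subsequence,
\begin{equation}\label{lim}
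\ex{F_\eps Y_\eps(v)}\to\chi\int uv\quad\text{for all }v\in H^\infty,\qquad
\eps^{-1}\unf\Gamma F_\eps\rightharpoonup\omega\quad\text{weakly}.
\end{equation}
For every $\theta\in C_c^\infty(\R^d)$ we have
\begin{equation}\label{struct}
\theta*\omega-J\nabla(\theta*u)\in L^2(\R^d;\pot).
\end{equation}
Moreover, along the subsequence, $\liminf\|F_\eps\|^2\ge\chi\int u^2$ and $\liminf\eps^{-2}\cE(F_\eps)\ge\cE_{\hom}(u)$.
\end{prop}
\textit{(The proof is in Section~\ref{S:2p}.)}
\medskip

The following estimate takes the place of the spectral gap. For $s\in\mathbb N$ we build a random set $A_s$. First draw $p$ uniformly from $[\frac13,\frac23]$. Then add to $\Lambda_s$ each site of the layer $\Lambda_{s+2R}\setminus\Lambda_s$ independently with probability $p$. We write $\mathbf P$ and $\bE$ for the corresponding probability and expectation.

A bond $b=(x,i)$ is \emph{interior} for a set $A$ if $x+\Lambda_R\subset A$. It is a \emph{boundary} bond, written $b\in\partial A$, if it is not interior and $b\cap A\neq\emptyset$. Note that
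\begin{equation}\label{near}
(x,i)\in\partial A_s\quad\Longrightarrow\quad\big||x|_\infty-s\big|\le3R .
\end{equation}

\begin{lemma}[Boundary estimate]\label{L:bd}
There is $C<\infty$ such that for all $F$ in the domain of $\cE$,
\[
\sum_{s\ge1}\bE\sum_{b\in\partial A_s}\|\Gamma_bE_{A_s}F\|^2\le C\big(\|F\|^2+\cE(F)\big).
\]
\end{lemma}
\textit{(The proof is in Section~\ref{S:2p}.)}

\begin{lemma}[Recovery sequence]\label{L:rec}
Let $v\in H^\infty$, let $w=(w_1,\dots,w_d)$ be local functions, and set
\[
V^w_\eps=Y_\eps(v)+\eps\sum_jY_\eps(w_j,\partial_jv),\qquad
\omega^w=J\nabla v+\sum_j\partial_jv\,\bar\Gamma w_j .
\]
Then $\|V^w_\eps-Y_\eps(v)\|\to0$, and $\eps^{-1}\unf\Gamma V_\eps^w\to\omega^w$ strongly. The excess energy $\Delta(w)=\int\|\omega^w\|^2dy-\cE_{\hom}(v)$ satisfies $\inf_w\Delta(w)=0$.
\end{lemma}
\textit{(The proof is in Section~\ref{S:2p}.)}

\subsection{Proofs}\label{S:2p}

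We begin with some notation. Let $\partial_xF$ be the value of $F$ at $\eta_x=1$ minus its value at $\eta_x=0$. Write $\bar\eta_x=1-\eta_x$ and $\pi_x=E_{\{x\}^c}\eta_x$. The adjoint of $\partial_x$ in $L^2(\mu)$ is
\[
\beta_x\psi=\Big(\frac{\eta_x}{\pi_x}-\frac{\bar\eta_x}{1-\pi_x}\Big)E_{\{x\}^c}\psi .
\]
It preserves local functions and satisfies $E_{\{x\}^c}\beta_x\psi=0$. If $M$ does not depend on $\eta_x$, then $\beta_x(M\psi)=M\beta_x\psi$.

For $q\in\cH$ and a finite set $\Lambda$, let $q_\Lambda$ be the unique $\cF_\Lambda$-measurable function such that $\dex{q,\varphi}=\ex{q_\Lambda\varphi}$ for all $\cF_\Lambda$-measurable $\varphi$. Cylinder sets have positive measure, so almost sure identities for $q_\Lambda$ hold everywhere.

\begin{lemma}\label{L:dense}
The functions $\beta_0\psi$, with $\psi$ local, are dense in $\cH$.
\end{lemma}
\begin{proof}
Let $q$ be orthogonal to these functions, and hence to all $\beta_x\psi$. Let $\varphi$ be supported in $\Lambda_n$, and put $\Lambda=\Lambda_{n+R}$. Then $\partial_xq_\Lambda=0$ for all $x\in\Lambda_n$. The function $\varphi_n=E_{\Lambda_n^c}\varphi$ is $\cF_\Lambda$-measurable, so
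\[
\dex{q,\varphi}=\ex{q_\Lambda\varphi}=\ex{q_\Lambda\varphi_n}=\dex{q,\varphi_n}.
\]
By (A1) with $A=\Lambda_n^c$, the variance of $\varphi_n$ tends to zero. By (A2),
\[
\dex{\varphi_n,\varphi_n}\le\sum_x\min\{\gamma(x),\operatorname{Var}\varphi_n\}\to0 .
\]
Thus $q=0$.
\end{proof}

\begin{lemma}\label{L:avg}
Let $\varphi,\zeta$ be local with $E_{\{0\}^c}\varphi=0$. Let $M_n$ be the average of $\tau_y\zeta-\ex\zeta$ over $y\in\Lambda_{2n}\setminus\Lambda_n$. Then $\varphi M_n\to0$ in $\cH$.
\end{lemma}
\begin{proof}
For large $n$ the function $M=M_n$ does not depend on $\eta_0$. Hence $\varphi M$ is centred, and
\[
\dex{\varphi M,\varphi M}=\sum_z\ex{\varphi\,M\,\tau_z\varphi\,\tau_zM}.
\]
Each term is at most $C\|M\|^2$, which tends to zero by \eqref{young}. It therefore suffices to consider those $z$ for which neither $z$ nor $-z$ lies in the support of $\varphi$.

Write $M=M'+m$, where $M'$ is $M$ evaluated at $\eta_z=0$. Write $\tau_zM=M''+m'$, where $M''$ is $\tau_zM$ evaluated at $\eta_0=0$. Then $|m|,|m'|\le Cn^{-d}$, and $m=0$ unless $|z|\le Cn$. Conditioning on $\cF_{\{z\}^c}$ gives $\ex{\varphi M'\tau_z\varphi\,\tau_zM}=0$. Conditioning on $\cF_{\{0\}^c}$ gives $\ex{\varphi\, m\,\tau_z\varphi\,M''}=0$. The remaining terms $\ex{\varphi\,m\,\tau_z\varphi\,m'}$ add up to $O(n^{-d})$.
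\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:BG}]
Let $\cR\subset\cH$ be the closed span of the functions $\Gamma_b^*\psi$ with $\psi$ local. Exchanges conserve the number of particles, so $\eta_0\perp\cR$. Since $\dex{\eta_0,\beta_01}=1$, we have $\chi>0$. We first show that $\cR^\perp=\R\eta_0$. Let $q\in\cR^\perp$.
\smallskip

\textit{Step 1. Invariance under permutations.}
If $b$ is interior for $\Lambda$, then $\Gamma_bq_\Lambda=0$. So $q_\Lambda$ is invariant under exchanges of positive rate along interior bonds. Let $b=(0,i)$ and let $\psi$ be local. For $\Lambda$ large we obtain $\mathbf 1_{G_n}\nabla_bq_\Lambda=0$, and therefore
\[
\dex{q,\nabla_b^*\psi}=\dex{q,\varphi_n},\qquad\varphi_n:=\nabla_b^*(\mathbf 1_{G_n^c}\psi).
\]
The function $\varphi_n$ is supported in $\Lambda_{n+C}$ and satisfies $E_{b^c}\varphi_n=0$. Hence $\ex{\varphi_n\tau_x\varphi_n}=0$ for $|x|_\infty>n+C+1$. By (A3),
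\[
\dex{\varphi_n,\varphi_n}\le Cn^d\mu(G_n^c)\to0 .
\]
Thus $q\perp\nabla_b^*\psi$ for all bonds $b$ and all local $\psi$. It follows that $q_{\Lambda_{m+R}}$ is invariant under all permutations of $\Lambda_m$, for every $m$.
\smallskip

\textit{Step 2. The space $\cR^\perp$ is one-dimensional.}
Let $\psi$ be local. Replacing $\psi$ by $\bar\eta_0(1-\pi_0)^{-1}E_{\{0\}^c}\psi$ does not change $\beta_0\psi$. So we may assume that $\psi=0$ whenever $\eta_0=1$. Let $y\ne0$ lie outside the support of $\psi$, and let $\Lambda$ be a large cube. By Step~1, $\partial_0q_\Lambda=\partial_yq_\Lambda$ on $\{\eta_0=\eta_y=0\}$. Therefore
\[
\dex{q,\bar\eta_y\beta_0\psi}=\ex{\psi\bar\eta_y\,\partial_0q_\Lambda}=\ex{\psi\bar\eta_y\,\partial_yq_\Lambda}
=\dex{q,\psi\beta_y\bar\eta_y}=\dex{q,(\tau_{-y}\psi)\,\beta_0\bar\eta_0}.
\]
We average over $y\in\Lambda_{2n}\setminus\Lambda_n$ and apply Lemma~\ref{L:avg} on both sides. This gives
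\[
(1-\rho)\dex{q,\beta_0\psi}=\ex\psi\,\dex{q,\beta_0\bar\eta_0}.
\]
By Lemma~\ref{L:dense}, the functional $q\mapsto\dex{q,\beta_0\bar\eta_0}$ is injective on $\cR^\perp$. Hence $\cR^\perp=\R\eta_0$.
\smallskip

\textit{Step 3. Conclusion.}
For $\varphi=\Gamma_b^*\psi$ the Cauchy--Schwarz inequality gives
\[
|\ex{F_\eps Y_\eps(\varphi,v)}|=\eps^{d/2}\Big|\sum_xv(\eps x)\ex{\tau_x\psi\,\Gamma_{b+x}F_\eps}\Big|\le C\cE(F_\eps)^{1/2}\to0 .
\]
For a general local $\varphi$, Step~2 shows that $\varphi-\chi^{-1}\dex{\varphi,\eta_0}\eta_0\in\cR$. We approximate this element in $\cH$ by finite sums of the above form and use \eqref{young}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:static}]
We use Stein's method for conditionally centred fields, as in \cite{CJ}. By \eqref{young} and Lemma~\ref{L:dense}, it suffices to show that $Z=Y_\eps(\varphi,v)$ is asymptotically Gaussian with variance $\sigma^2=\dex{\varphi,\varphi}\int v^2$, for $\varphi=\beta_0\psi$ and $v\in C_c^\infty$.

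Put $\tilde\varphi=\sum_z\partial_0\tau_z\varphi$. This function is local, $\ex{\psi\tilde\varphi}=\dex{\varphi,\varphi}$, and $\partial_xZ=\eps^{d/2}\big(v(\eps x)\tau_x\tilde\varphi+O(\eps)\big)$. For $g\in C_b^2(\R)$, Taylor's formula gives
\[
\ex{Zg(Z)}=\eps^{d/2}\sum_xv(\eps x)\ex{\tau_x\psi\,\partial_xg(Z)}
=\Big\langle g'(Z)\,\eps^d\sum_xv(\eps x)^2\tau_x(\psi\tilde\varphi)\Big\rangle+o(1).
\]
By \eqref{young}, the inner sum converges to $\sigma^2$ in $L^2(\mu)$. Since $Z$ is bounded in $L^2(\mu)$, every limit law $\nu$ satisfies $\int tg\,d\nu=\sigma^2\int g'\,d\nu$. This identity characterizes the Gaussian law.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:bd}]
For a site $y$ and a set $A$ let
\[
I_y(A)=\|E_{A\cup\{y\}}F-E_{A\setminus\{y\}}F\|^2=\|E_{A\cup\{y\}}F\|^2-\|E_{A\setminus\{y\}}F\|^2 .
\]
Write $S_s=\Lambda_{s+2R}\setminus\Lambda_s$, and let $\bE_p$ be the expectation for a fixed value $p\in[0,1]$. The Margulis--Russo formula reads
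\[
\frac{d}{dp}\bE_p\|E_{A_s}F\|^2=\sum_{y\in S_s}\bE_pI_y(A_s)\ge0 .
\]
We integrate over $p$ and sum over $s$. The result telescopes:
\begin{equation}\label{russo}
\sum_s\sum_{y\in S_s}\bE I_y(A_s)\le3\sum_s\big(\|E_{\Lambda_{s+2R}}F\|^2-\|E_{\Lambda_s}F\|^2\big)\le6R\|F\|^2 .
\end{equation}

Fix $s$ and $b=(x,i)$, and write $A=A_s$. We define a modified set $A'$.
\begin{itemize}
\item If $x+\Lambda_R\subset\Lambda_{s+2R}$, let $A'=A\cup(x+\Lambda_R)$. Then $\Gamma_bE_{A'}F=E_{A'}\Gamma_bF$ by \eqref{comm}.
\item Otherwise $|x|_\infty>s+R$, so that $b\cap\Lambda_s=\emptyset$. Let $A'=A\setminus b$. Then $\Gamma_bE_{A'}F=0$.
\end{itemize}
In both cases
\[
\|\Gamma_bE_AF\|^2\le2\|\Gamma_bF\|^2+C\|E_AF-E_{A'}F\|^2 .
\]
The set $A'$ arises from $A$ by prescribing, one after another, the membership of a deterministic list of sites $y_j\in S_s\cap(x+\Lambda_R)$. Either all of them are added or all are removed. Let $A^{(j)}$ be the intermediate sets. By orthogonality of martingale increments,
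\[
\|E_AF-E_{A'}F\|^2\le\sum_jI_{y_j}(A^{(j)}).
\]
Since $\frac13\le p\le\frac23$, the law of $A^{(j)}$ has density at most $3^{|\Lambda_R|}$ with respect to the law of $A$. Hence
\[
\bE\|\Gamma_bE_{A_s}F\|^2\le2\|\Gamma_bF\|^2+C\sum_{y\in S_s\cap(x+\Lambda_R)}\bE I_y(A_s).
\]
We sum over the pairs $(s,b)$ allowed by \eqref{near}. Each $b$ occurs for boundedly many $s$, and each pair $(s,y)$ for boundedly many $b$. The claim follows from \eqref{russo}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:rec}]
The first claim follows from \eqref{young}. Since the $w_j$ are local, Taylor's formula gives
\begin{equation}\label{taylor}
\big|\eps^{-1-d/2}\tau_{-x}\Gamma_{x,i}V^w_\eps-\omega^w_i(\eps x)\big|\le C\eps\sup_{|y-\eps x|\le C\eps}|\nabla^2v(y)| ,
\end{equation}
uniformly in $\eta$. By Sobolev's inequality, local suprema of the derivatives of $v\in H^\infty$ are square integrable. This yields the strong convergence. For the last claim, choose $w_j$ such that $Je_j+\bar\Gamma w_j$ approaches the orthogonal projection of $Je_j$ onto $(\pot)^\perp$, and use \eqref{D}.
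\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:comp}]
\textit{Step 1. Existence of the limits.}
By \eqref{young},
\[
\limsup|\ex{F_\eps Y_\eps(v)}|\le\sqrt\chi\,\|v\|_{L^2}\limsup\|F_\eps\|.
\]
A diagonal argument and the Riesz theorem give $u$, together with the lower bound on $\|F_\eps\|$. The unfolded gradients are bounded because $\unf$ is an isometry. This gives $\omega$.

In Steps 2--4 we assume that $u=0$, and we show that $\omega(y)\in\pot$ for a.e.\ $y$. By Proposition~\ref{P:BG}, the assumption $u=0$ implies
\begin{equation}\label{null}
\ex{F_\eps Y_\eps(\varphi,v)}\to0\qquad\text{for all local }\varphi\text{ and all }v\in C_c^\infty .
\end{equation}

\textit{Step 2. Approximation by potential fields.}
Fix $\vartheta\in C_c^\infty((0,\infty))$ with $\vartheta\ge0$, and define the local function
\[
w_\eps=\eps^{d/2}\sum_s\vartheta(\eps s)\,\bE E_{A_s}F_\eps .
\]
By \eqref{comm} we have $\bar\Gamma w_\eps=N_\eps+B_\eps$, where
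\begin{align*}
N_{\eps,i}&=\eps^{d/2}\sum_s\vartheta(\eps s)\,\bE\sum_{x:\,x+\Lambda_R\subset A_s}\tau_{-x}E_{A_s}\Gamma_{x,i}F_\eps,\\
B_{\eps,i}&=\eps^{d/2}\sum_s\vartheta(\eps s)\,\bE\sum_{x:\,(x,i)\in\partial A_s}\tau_{-x}\Gamma_{x,i}E_{A_s}F_\eps .
\end{align*}
We show below that, weakly in $L^2(\mu)^d$,
\begin{equation}\label{goal}
N_\eps\rightharpoonup\int_0^\infty\vartheta(r)\int_{|y|_\infty<r}\omega(y)\,dy\,dr,\qquad B_\eps\rightharpoonup0 .
\end{equation}
The space $\pot$ is weakly closed, so it contains the first limit. The same argument applies to $\tau_{-\lfloor y_0/\eps\rfloor}F_\eps$, whose limits are $0$ and $\omega(y_0+\cdot)$. Letting $\vartheta$ concentrate near $0$ and normalizing, we obtain $\omega(y_0)\in\pot$ at every Lebesgue point $y_0$.
\smallskip

\textit{Step 3. The interior term.}
There are $O(\eps^{-1})$ values of $s$ and $O(\eps^{-d})$ values of $x$. By Cauchy--Schwarz, $\|N_\eps\|\le C\eps^{-1}\cE(F_\eps)^{1/2}\le C$. It therefore suffices to test $N_{\eps,i}$ with a function $\psi$ supported in some $\Lambda_K$, where $K\ge R$.

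If $|x|_\infty\le s-K$, then $(x,i)$ is interior and $E_{A_s}\tau_x\psi=\tau_x\psi$. There are $O(\eps^{-d})$ other pairs $(s,x)$ in the sum, and each $x$ occurs in boundedly many of them. Their contribution is at most $C\cE(F_\eps)^{1/2}\to0$. Hence
\[
\ex{N_{\eps,i}\psi}=\eps\sum_s\vartheta(\eps s)\;\eps^d\!\!\sum_{|x|_\infty\le s-K}\!\!\big\langle\psi\,(\eps^{-1}\unf\Gamma F_\eps)_i(\eps x)\big\rangle+o(1).
\]
The first part of \eqref{goal} now follows from \eqref{lim}.
\smallskip

\textit{Step 4. The boundary term.}
By \eqref{near}, only $O(\eps^{-d})$ pairs $(s,x)$ contribute to $B_\eps$. Cauchy--Schwarz and Lemma~\ref{L:bd} give
\[
\|B_\eps\|^2\le C\big(\|F_\eps\|^2+\cE(F_\eps)\big)\le C .
\]
So it again suffices to test with a local $\psi$. The function $\varphi=\Gamma_{0,i}^*\psi$ is local and centred, and $\ex{B_{\eps,i}\psi}=\ex{F_\eps\Phi_\eps}$ with
\[
\Phi_\eps=\eps^{d/2}\sum_{x,s}\vartheta(\eps s)\,\bE\big[\mathbf 1_{\{(x,i)\in\partial A_s\}}E_{A_s}\tau_x\varphi\big].
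\]
For $K\ge R$ let $\Phi_\eps^K$ be the same expression with $E_{A_s}$ replaced by $E_{A_s\cap(x+\Lambda_K)}$. Let $\delta_K$ be the supremum in (A1) for the function $\varphi$. We expand the square and use \eqref{near}, (A1) and (A2). This gives
\begin{equation}\label{loc}
\sup_\eps\|\Phi_\eps-\Phi_\eps^K\|^2\le C\sum_z\min\{4\gamma(z),\delta_K^2\}\to0\qquad\text{as }K\to\infty .
\end{equation}

Now fix $K$. Whether $(x,i)\in\partial A_s$ is determined by the set $(A_s-x)\cap\Lambda_K$. Therefore
\[
\Phi_\eps^K=\sum_S\eps^{d/2}\sum_xa^\eps_S(x)\,\tau_xE_S\varphi,\qquad
a_S^\eps(x)=\sum_s\vartheta(\eps s)\,\mathbf P\big((A_s-x)\cap\Lambda_K=S\big),
\]
where $S$ runs over the finitely many subsets of $\Lambda_K$ with $(0,i)\in\partial S$. By \eqref{near}, $a_S^\eps$ is uniformly bounded and supported in $\{|x|\le C/\eps\}$.

Suppose that one coordinate $\pm x_j=|x|_\infty$ exceeds the absolute values of all others by more than $2K+6R$. For the relevant $s$, the cubes $\Lambda_s$ and $\Lambda_{s+2R}$ then agree with half-spaces inside $x+\Lambda_K$. So the probability in $a_S^\eps(x)$ depends only on $S$, $j$, the sign, and $s-|x|_\infty$. Consequently
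\[
a_S^\eps(x)=\alpha(S,j,\pm)\,\vartheta(\eps|x|_\infty)+O(\eps)
\]
with constants $\alpha(S,j,\pm)$. Only $O(\eps^{1-d})$ sites of the support are not of this type. Hence, for every $\delta>0$, there is $v\in C_c^\infty$ with
\[
\limsup_{\eps\to0}\ \eps^d\sum_x|a_S^\eps(x)-v(\eps x)|^2\le\delta .
\]
Each $E_S\varphi$ is local and centred, so \eqref{young} and \eqref{null} give $\ex{F_\eps\Phi^K_\eps}\to0$. Together with \eqref{loc}, this proves the second part of \eqref{goal}.
\smallskip

\textit{Step 5. General $u$.}
For $\theta\in C_c^\infty$, the sequence $F_\eps^\theta=\eps^d\sum_z\theta(\eps z)\tau_zF_\eps$ is admissible. Its limits in the sense of \eqref{lim} are $\theta*u\in H^\infty$ and $\theta*\omega$. By \eqref{young} and Lemma~\ref{L:rec} with $w=0$, the sequence $F_\eps^\theta-Y_\eps(\theta*u)$ is admissible, with limits $0$ and $\theta*\omega-J\nabla(\theta*u)$. Steps 2--4 give \eqref{struct}.

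Finally, let $\theta\ge0$ with $\int\theta=1$. By weak lower semicontinuity, Young's inequality, \eqref{struct} and \eqref{D},
\[
\liminf\eps^{-2}\cE(F_\eps)\ge\int\|\omega\|^2dy\ge\int\|\theta*\omega\|^2dy\ge\cE_{\hom}(\theta*u).
\]
We let $\theta$ tend to the Dirac mass and apply Fatou's lemma in Fourier space.
\end{proof}

\section{Applications to equilibrium fluctuations}\label{S:3}

\subsection{The fluctuation theorem}

Start the process from $\mu$, and define the density fluctuation field
\[
Y^\eps_t(v)=\eps^{d/2}\sum_xv(\eps x)\big(\eta_x(\eps^{-2}t)-\rho\big),\qquad v\in\cS .
\]
Let $\mathcal A=\nabla\cdot D\nabla$, with $D$ as in \eqref{D}. The operators $e^{t\mathcal A}$ and $(1-\mathcal A)^{-1}$ preserve $\cS$, also when $D$ is singular.

\begin{thm}[Equilibrium fluctuations]\label{T:main}
Let Assumption~\ref{A:set} and (A1)--(A3) hold.
\begin{enumerate}[(i)]
\item (Relaxation). For all $f\in\cS$ and $t\ge0$,
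\[
\lim_{\eps\to0}\big\|e^{t\eps^{-2}L}Y_\eps(f)-Y_\eps(e^{t\mathcal A}f)\big\|=0 .
\]
\item (Gaussian limit). For every $T>0$, the process $Y^\eps$ converges in law in the Skorokhod space $\mathbb D([0,T];\cS')$ to the stationary Ornstein--Uhlenbeck process $Y$. This is the continuous centred Gaussian process with
\[
\mathbb E\big[Y_t(f)Y_s(g)\big]=\chi\int f\,e^{|t-s|\mathcal A}g\,dy .
\]
\end{enumerate}
\end{thm}
\textit{(The proof is in Section~\ref{S:3p}.)}

\subsection{Kawasaki dynamics at all non-critical temperatures}

We identify occupations with spins through $\sigma_x=2\eta_x-1$.

\begin{prop}\label{P:FKG}
Let $\mu$ be the plus or the minus state of a shift-invariant ferromagnetic pair interaction of finite range, in a constant external field. If $\sum_x\Cov(\eta_0,\eta_x)<\infty$, then (A1) and (A2) hold.
\end{prop}
\textit{(The proof is in Section~\ref{S:3p}.)}
\medskip

Consider the nearest-neighbour ferromagnetic Ising model at inverse temperature $\beta$ and field $h$. In its plus and minus states, the truncated two-point function decays exponentially whenever $(\beta,h)\ne(\beta_c,0)$. The last case of this statement, $d\ge3$ and $\beta>\beta_c$, was proved in \cite{DGR}, where references for the other cases are given. We obtain the following.

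\begin{corollary}[Ising model]\label{C:ising}
Let $d\ge2$ and $(\beta,h)\ne(\beta_c,0)$. Let $\mu$ be the plus or the minus state of the nearest-neighbour ferromagnetic Ising model. Then the conclusions of Theorem~\ref{T:main} hold for all strictly positive rates as in Assumption~\ref{A:set}, for example the Metropolis rates.
\end{corollary}

In particular, the corollary applies to the two coexisting phases at $h=0$, at every temperature below the critical one.

\subsection{The Kob--Andersen model}

Let $2\le k\le d$. In the Kob--Andersen model, $c_b=1$ if each endpoint of $b$ has at least $k-1$ empty neighbours outside $b$, and $c_b=0$ otherwise. The rate does not depend on the occupations in $b$, so every Bernoulli product measure is reversible.

\begin{lemma}\label{L:KA}
For the Bernoulli measure of any density $\rho\in(0,1)$, there are $C,c,\alpha>0$ such that $\mu(G_n^c)\le Ce^{-cn^\alpha}$.
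\end{lemma}
\textit{(The proof is in Appendix~\ref{App}.)}

\begin{corollary}[Kob--Andersen model]\label{C:KA}
For all $2\le k\le d$ and $\rho\in(0,1)$, the conclusions of Theorem~\ref{T:main} hold for the Kob--Andersen model, with $\chi=\rho(1-\rho)$.
\end{corollary}

\begin{remark}
Theorem~\ref{T:main} neither requires nor asserts that $D$ is positive definite. For lower bounds on $D$ we refer to \cite{SY} in the case of strictly positive rates, and to \cite{Sha} for the Kob--Andersen model.
\end{remark}

\subsection{Proofs}\label{S:3p}

\begin{proof}[Proof of Theorem~\ref{T:main}]
\textit{Step 1. Convergence of resolvents.}
Let $f\in\cS$ and $v=(1-\mathcal A)^{-1}f$. The function $U_\eps=(1-\eps^{-2}L)^{-1}Y_\eps(f)$ minimizes
\[
\mathcal I_\eps(F)=\|F\|^2+\eps^{-2}\cE(F)-2\ex{FY_\eps(f)},
\]
and $v$ minimizes
\[
\mathcal I_0(u)=\chi\int u^2+\cE_{\hom}(u)-2\chi\int uf .
\]
Since $\mathcal I_\eps(U_\eps)\le0$, the sequence $(U_\eps)$ is admissible. Proposition~\ref{P:comp}, applied along arbitrary subsequences, gives $\liminf\mathcal I_\eps(U_\eps)\ge\mathcal I_0(v)$. Lemma~\ref{L:rec} gives $\mathcal I_\eps(V^w_\eps)\to\mathcal I_0(v)+\Delta(w)$. As $\mathcal I_\eps$ is quadratic with minimizer $U_\eps$, we conclude that
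\begin{equation}\label{strong}
\limsup_{\eps\to0}\Big(\|U_\eps-V_\eps^w\|^2+\eps^{-2}\cE(U_\eps-V_\eps^w)\Big)
=\limsup_{\eps\to0}\big(\mathcal I_\eps(V^w_\eps)-\mathcal I_\eps(U_\eps)\big)\le\Delta(w).
\end{equation}
Taking the infimum over $w$, we obtain $\|U_\eps-Y_\eps(v)\|\to0$.
\smallskip

\textit{Step 2. Proof of (i).}
Iterating Step~1 gives
\[
\big\|P\big((1-\eps^{-2}L)^{-1}\big)Y_\eps(f)-Y_\eps\big(P((1-\mathcal A)^{-1})f\big)\big\|\to0
\]
for every polynomial $P$. Both resolvents are self-adjoint with spectrum in $[0,1]$. For $t>0$, the function $r\mapsto e^{-t(1/r-1)}$ extends continuously to $[0,1]$. We approximate it uniformly by polynomials and use \eqref{young}.
\smallskip

\textit{Step 3. Martingales.}
For $F$ in the domain of $L$ let
\[
M^F_t=F(\eta(\eps^{-2}t))-F(\eta(0))-\int_0^t\eps^{-2}LF(\eta(\eps^{-2}s))\,ds .
\]
This is a martingale with $\mathbb E|M^F_t|^2=2t\eps^{-2}\cE(F)$. Let $v\in\cS$. The jumps of $M^{V_\eps^w}$ are uniformly $O(\eps^{d/2})$. Its predictable quadratic variation is the time integral of $2\eps^{-2}\sum_b(\Gamma_bV^w_\eps)^2$ along the stationary process. By \eqref{taylor} and \eqref{young}, this function converges in $L^2(\mu)$ to the constant $2\int\|\omega^w\|^2dy$. By the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, $M^{V^w_\eps}$ converges in law to a Brownian motion with variance $2\big(\cE_{\hom}(v)+\Delta(w)\big)t$.
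\smallskip

\textit{Step 4. Tightness.}
Take $w=0$, so that $V_\eps^w=Y_\eps(v)$, and put $M=M^{Y_\eps(v)}$. Let $\widehat M$ be the same martingale for the process reversed in time on $[0,T]$. By reversibility it has the same law as $M$. The decomposition of Lyons and Zheng \cite{LZ} reads
\[
Y^\eps_t(v)-Y^\eps_0(v)=\tfrac12M_t-\tfrac12\big(\widehat M_T-\widehat M_{(T-t)-}\big).
\]
By Step~3, $Y^\eps(v)$ is tight and all its limit points are continuous. By Mitoma's criterion \cite{Mit}, the same holds for $Y^\eps$ in $\mathbb D([0,T];\cS')$.
\smallskip

\textit{Step 5. Identification of the limit.}
Let $v\in\cS$ and $f=v-\mathcal Av$. By Step~1, $U_\eps-Y_\eps(v)\to0$ in $L^2(\mu)$. Since $\eps^{-2}LU_\eps=U_\eps-Y_\eps(f)$, also $\eps^{-2}LU_\eps-Y_\eps(\mathcal Av)\to0$. By stationarity, for each fixed $t$,
\[
Y^\eps_t(v)-Y^\eps_0(v)-\int_0^tY_s^\eps(\mathcal Av)\,ds-M^{U_\eps}_t\to0\qquad\text{in }L^2 .
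\]
The variables $M_t^{U_\eps}$ are bounded in $L^2$. So, for every limit point $Y$, the process
\[
M_t(v)=Y_t(v)-Y_0(v)-\int_0^tY_s(\mathcal Av)\,ds
\]
is a continuous martingale in the filtration of $Y$. By \eqref{strong},
\[
\limsup_{\eps\to0}\mathbb E\big|M_t^{U_\eps}-M_t^{V^w_\eps}\big|^2\le2t\Delta(w).
\]
We let $\Delta(w)\to0$ and use Step~3. It follows that $M(v)$ is a Brownian motion with quadratic variation $2t\chi\int\nabla v\cdot D\nabla v$. By Lemma~\ref{L:static}, $Y_0$ is white noise of variance $\chi$.

This is the martingale problem of Holley and Stroock \cite{HS}, see also \cite[Chapter 11]{KL}. Testing with $e^{(t-r)\mathcal A}v$ for $r\in[s,t]$ shows that, given the past up to time $s$, the variable $Y_t(v)$ is Gaussian with mean $Y_s(e^{(t-s)\mathcal A}v)$ and variance $\chi\int\big(v^2-(e^{(t-s)\mathcal A}v)^2\big)$. This determines the law of $Y$ and proves (ii).
\end{proof}

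\begin{proof}[Proof of Proposition~\ref{P:FKG}]
By symmetry we may assume that $\mu$ is the plus state. We use the FKG inequality and monotonicity in the boundary condition, in the spirit of \cite{Foe,New}.
\smallskip

\textit{Step 1. Proof of (A1).}
Every local function is a difference of increasing ones. So let $\varphi$ be increasing and supported in $\Lambda_K$. Let $\mu_K^+$ be the Gibbs measure in $\Lambda_K$ with plus boundary condition, and put $g=\mu_K^+(\varphi\,|\,\cF_{A\cap\Lambda_K})$. Then $g$ is increasing and $E_{A\cup\Lambda_K^c}\varphi\le g$. Hence $E_A\varphi\le g$ and $E_{A\cap\Lambda_K}\varphi\le g$. Both left-hand sides have mean $\ex\varphi$, while $\ex g\le\mu_K^+(g)=\mu_K^+(\varphi)$. Therefore
\[
\ex{|E_A\varphi-E_{A\cap\Lambda_K}\varphi|}\le2\big(\mu_K^+(\varphi)-\ex\varphi\big)\to0 ,
\]
uniformly in $A$. Since $\varphi$ is bounded, (A1) follows.
\smallskip

\textit{Step 2. Proof of (A2).}
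By martingale convergence it suffices to consider finite sets $A$ and $B$. Then $E_A$ preserves increasing local functions, and $\mu(\cdot\,|\,\cF_A)$ satisfies the FKG inequality. For increasing local $\ell$ and $G$ this gives
\begin{equation}\label{fkg}
\Cov(E_A\ell,G)=\Cov(\ell,G)-\ex{\Cov(\ell,G\,|\,\cF_A)}\le\Cov(\ell,G).
\end{equation}
Choose $\ell=C\sum_{y\in\Lambda_K}\eta_y$ such that $\ell\pm\varphi$ and $\ell\pm\varphi'$ are increasing. By FKG, the four covariances of $E_A(\ell\pm\varphi)$ with $E_B\tau_x(\ell\pm\varphi')$ are non-negative. Adding them in pairs and applying \eqref{fkg} twice, we find
\[
|\Cov(E_A\varphi,E_B\tau_x\varphi')|\le\Cov(E_A\ell,E_B\tau_x\ell)\le\Cov(\ell,\tau_x\ell).
\]
The right-hand side is summable in $x$ by assumption.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{L:KA}}\label{App}

The argument uses the frames of Toninelli, Biroli and Fisher \cite{TBF}. We include it for completeness.

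Let $Q$ be an $m$-dimensional lattice rectangle with at least three sites on each side. Its \emph{shell} is the set of sites that have an extremal coordinate. An exchange in $Q$ is \emph{$m$-legal} if each endpoint has at least $m-1$ empty neighbours in $Q$ outside the bond. Such exchanges can be undone. For $m=d$ they have positive rate for every $k\le d$. We call $Q$ \emph{frameable} if $m$-legal exchanges can empty its shell.
\smallskip

\textit{Step 1. Moving an empty slice.}
Let $m\ge2$, and let $S,S'$ be adjacent parallel $(m-1)$-dimensional slices of $Q$, with $S$ empty. Every $(m-1)$-legal exchange in $S'$ is then $m$-legal.

If in addition the shell of $S'$ is empty, the contents of $S$ and $S'$ can be swapped. Indeed, exchange the corresponding non-shell sites in lexicographic order. At position $x$, the $m-1$ sites $x-e_j$ in $S'$ are empty, and so are the $m-1$ sites $x+e_j$ in $S$.
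\smallskip

\textit{Step 2. Exchanges inside a frame.}
If the shell of $Q$ is empty, then any two neighbouring non-shell sites can be exchanged by $m$-legal moves, leaving all other sites unchanged. This is clear for $m=1$. For $m\ge2$, choose a slice $S'$ that contains the two sites. By Step~1 we can move a parallel empty face next to $S'$. We perform the exchange within $S'$ by induction, and then move the empty slice back.
\smallskip

\textit{Step 3. Probability of being frameable.}
Suppose that $Q$ is frameable, and that a slice $S'$ attached to one of its faces is frameable in dimension $m-1$. Then $Q\cup S'$ is frameable. To see this, empty the shell of $Q$, empty the shell of $S'$ using Step~1, and swap $S'$ with the adjacent face.

We claim that, for each $m$, a rectangle with side lengths in $[n,n']$ fails to be frameable with probability at most $C(n')^Ce^{-cn^\alpha}$, for some $C,c,\alpha>0$. For $m=1$ two vacancies suffice, and the claim is clear. Assume the claim for $m-1$.

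A large cube can be grown from a corner cube of side $n_0$ by attaching, for each $j\ge n_0$, $m$ slices with sides in $\{j,j+1\}$. For large $n_0$, all these slices are frameable with probability at least $\frac12$. Independently, the corner cube is empty with positive probability. So every large cube is frameable with probability at least some $c_0>0$.

A rectangle with sides in $[n,n']$ contains at least $c\sqrt n$ disjoint cubes of side $\lceil\sqrt n\rceil$. It is frameable if one of these cubes is frameable and all its $(m-1)$-dimensional subrectangles with sides at least $\sqrt n$ are frameable. A union bound proves the claim for $m$, with $\alpha$ replaced by $\min\{\alpha,1\}/2$.
\smallskip

\textit{Step 4. Conclusion.}
Suppose that $\Lambda_n$ is frameable for both $\eta$ and $\eta^b$. The two resulting configurations have empty shells and the same number of particles in $\Lambda_n$. By Step~2 they are connected by $d$-legal moves, so $\eta\in G_n$. Since $\eta^b$ has the same law as $\eta$, the lemma follows from Step~3. \qed

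\end{document}
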